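\documentclass[12pt]{article}
\usepackage[cm]{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\cost{\mathcal{C}}

\title{Monotone maps and exponential mixing bounds \\ for the flows of convex Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A basic question about an incompressible flow is how fine a mixture it can produce at a given cost.
Bressan conjectured that the mixing scale is at least exponentially small in the total variation of the velocity field.
This has recently been disproved, although it is true for planar shear flows.

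We prove the exponential bound, in every dimension, for the flow of any time-dependent semiconvex Hamiltonian.
The rate depends only on the \emph{lower} bound for the Hessian, so the velocity gradient may be a singular measure.
More generally, the bound holds for sums of monotone maps multiplied by skew-symmetric matrices, with the cost measured by the total variations of these maps.
The proof rests on a new $L^1$ maximal inequality for the transverse increments of a monotone map over balls whose radius is a $1$-Lipschitz function of the centre.

We also obtain logarithmic estimates for the stability of these flows and for their zero-diffusion limit.
As applications, Bressan's conjecture holds for time-dependent plane-wave shears in all dimensions, and the periodic semigeostrophic equations mix at most exponentially fast in dual variables, at a rate independent of any bounds on the density.
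\end{abstract}

\section{Introduction}

Stirring draws an initially solid region of fluid into ever thinner filaments, and one would like to know how quickly this can happen.
For a Lipschitz velocity field $u$ on the torus $\T^n=\R^n/\Z^n$, Gr\"onwall's inequality shows that lengths shrink at most exponentially in $\int\|Du_t\|_\infty\,dt$.
Many velocity fields of interest are far from Lipschitz, and slip discontinuously along hypersurfaces.
Bressan \cite{bressan} conjectured that the $L^1$ norm is enough: a nearly incompressible flow that mixes two halves of the torus to a small scale $\epsilon$ should satisfy
\begin{equation}
\label{conj}
\int_0^T\|Du_t\|_{L^1}\,dt\ \ge\ c\log(1/\epsilon).
\end{equation}
Bou-Rabee and Cooperman \cite{BRC} have recently shown that (\ref{conj}) is false in general.
It remains to decide which classes of rough velocity fields do obey an exponential bound.

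A natural class consists of the Hamiltonian fields
\begin{equation}
\label{ham}
u_t=J\nabla\psi_t,\qquad J^\top=-J,\quad\|J\|\le1,\qquad D^2\psi_t\ge-\lambda(t)I,
\end{equation}
where $\lambda\ge0$.
These have bounded variation and in general no further integrability of the gradient.
They may jump across curved hypersurfaces, or across the faces of a polyhedral tessellation that changes arbitrarily with time.
They arise whenever the stream function comes from an optimal transport problem, as it does in the semigeostrophic model of atmospheric fronts \cite{BB,loeper}.
We prove that a flow of the form (\ref{ham}) can mix to a small scale $\epsilon$ only if
\begin{equation}
\label{mainintro}
\int_0^T\lambda(t)\,dt\ \ge\ c_n\log(1/\epsilon).
\end{equation}
Thus a one-sided bound on the Hessian limits mixing just as a two-sided bound does.
Note that (\ref{ham}) gives no one-sided Lipschitz bound on $u_t$: the symmetric part of $Du_t$ is trace-free, and may be unbounded above and below.

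Earlier proofs of exponential bounds are of two kinds.
The first kind assumes more than integrability of the gradient.
Crippa and De Lellis \cite{CDL} proved (\ref{conj}) with $L^1$ replaced by $L^p$, $p>1$, or by $L\log L$, and Had\v{z}i\'c, Seeger, Smart and Street \cite{HSSS} treated the local Hardy space.
These spaces contain no fields with jump discontinuities.
The second kind assumes special structure in the plane.
It covers autonomous fields \cite{BM}, compositions of quarter turns of squares \cite{HSSS}, and fields that are a shear at each time \cite{cooperman}.
Cooperman's theorem on shears is the closest to ours.
We use his functional, the integral of the logarithm of the distance to an advected set.
His estimate of its derivative uses the fact that a shear depends on one coordinate only, which has no counterpart for (\ref{ham}).
For general fields of bounded variation, Huysmans and Said \cite{HS} bound the mixing scale below in terms of a tower of exponentials.
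To our knowledge this was also the best published bound for (\ref{ham}), even when $n=2$.

Our main contribution is a static inequality for monotone maps (Section \ref{sect:max}).
Over a ball, the increment of a monotone map splits into a radial and a transverse part.
We show that the largest transverse part satisfies a strong $L^1$ estimate whenever the radius is a $1$-Lipschitz function of the centre.
The radial part does not, but multiplication by a skew-symmetric matrix removes its effect on distances.
In Section \ref{sect:mix} we deduce mixing and stability bounds, and in Section \ref{sect:diff} a rate for the zero-diffusion limit.
Section \ref{sect:ex} treats shears, the fields (\ref{ham}), and the semigeostrophic equations.
We do not determine the optimal mixing rate among all fields of bounded variation.
The longer proofs are collected in the appendix.

\section{Background}

Throughout, $n\ge2$, and $C$ denotes a constant that depends only on $n$ and may change from line to line.
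Functions and sets on $\T^n$ are identified with their periodic lifts to $\R^n$.
We write $|\cdot|$ for Lebesgue measure and for the Euclidean norms of vectors and matrices, and $\|A\|$ for the operator norm of a matrix.
For $p,y\in\R^n$ set $|p\wedge y|=(|p|^2|y|^2-\langle p,y\rangle^2)^{1/2}$.
If $A$ is skew-symmetric, then $\langle Ay,y\rangle=0$, and so
\begin{equation}
\label{skew}
|\langle Ap,y\rangle|\le\|A\|\,|p\wedge y|.
\end{equation}

\subsection{Monotone maps}
A map $m:\R^n\to\R^n$ is \emph{monotone} if $\langle m(x)-m(y),x-y\rangle\ge0$ for all $x,y$.
Any selection of the subdifferential of a convex function on $\R^n$ is monotone.
Monotone maps are locally bounded and locally of bounded variation \cite{AA}, and mollification preserves monotonicity.
If $m$ is $C^1$ and monotone, the symmetric part of $Dm$ is positive semidefinite.

\subsection{Flows}
A \emph{regular Lagrangian flow} of an integrable field $u$ on $[0,T]\times\T^n$ is a measurable family of maps $X_t:\T^n\to\T^n$ with two properties.
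For almost every $x$, the curve $t\mapsto X_t(x)$ is an absolutely continuous integral curve of $u$ starting at $x$.
Further, there is a \emph{compression constant} $L\ge1$ with $|X_t^{-1}(E)|\le L|E|$ for all $t$ and all Borel sets $E$.

\begin{theorem}[\cite{ambrosio}]
\label{ambthm}
Let $u\in L^1([0,T];BV(\T^n))$ be bounded and divergence-free.
Then $u$ has a regular Lagrangian flow, which is unique up to null sets and preserves volume.
The unique bounded weak solution of $\partial_t\alpha+\nabla\cdot(\alpha u)=0$ with initial datum $\alpha_0\in L^\infty$ is the pushforward of $\alpha_0$ by $X_t$.
\end{theorem}

In Bressan's sense, $X_T$ \emph{mixes to scale $\epsilon$} if every ball of radius $\epsilon$ contains at least a fixed proportion of fluid from each of $\{0\le x_n<1/2\}$ and $\{1/2\le x_n<1\}$.
To rule this out it is enough to find one ball of radius $\epsilon$ that receives fluid from only one half.

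\section{A maximal inequality for monotone maps}
\label{sect:max}

\begin{definition}
Let $\delta:\R^n\to[0,\infty)$ be $1$-Lipschitz.
For a continuous map $m:\R^n\to\R^n$, define the \emph{transverse} and \emph{radial maximal functions}
\begin{align*}
\mathcal{T}_\delta m(x)&=\max_{|y-x|\le\delta(x)}\frac{|(m(y)-m(x))\wedge(y-x)|}{\delta(x)^2},\\
\mathcal{R}_\delta m(x)&=\max_{|y-x|\le\delta(x)}\frac{|\langle m(y)-m(x),y-x\rangle|}{\delta(x)^2}.
\end{align*}
Both are set to zero where $\delta(x)=0$.
\end{definition}

In our applications $\delta$ is the distance to a closed set, which may have structure on arbitrarily many scales.
Our first main result is uniform over all such sets.

\begin{theorem}[Transverse maximal inequality]
\label{maxthm}
Let $m:\R^n\to\R^n$ be $C^1$ and monotone, and let $\delta:\R^n\to[0,\infty)$ be $1$-Lipschitz.
For a Borel set $E$, let $E^*$ be the union of the open balls $B(x,\delta(x))$, $x\in E$.
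Then
\begin{equation}
\label{maxineq}
\int_E\mathcal{T}_\delta m\,dx\le C\int_{E^*}|Dm|\,dy.
\end{equation}
\end{theorem}
\begin{proof}
See Appendix \ref{app:max}.
\end{proof}

The idea is as follows.
Variation of $m$ well inside the ball $B(x,\delta(x))$ is harmless, because each point lies well inside balls of only one scale.
A point can, however, lie near the boundary of balls of many scales.
We show that variation near the boundary matters only where the leading eigenvector of the symmetric part of $Dm$ points almost exactly at the centre $x$.
A given point therefore contributes only to centres in a thin double cone, and the volumes of these cones give a convergent series.

\subsection{Sharpness of the hypotheses}
Let $\varphi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$.
For small $s>0$ put $m(y)=\varphi(y_n/s)e_n$, $\delta(x)=|x_n|+2s$ and $E=[0,1]^n$.
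The right side of (\ref{maxineq}) stays bounded as $s\to0$.
After any one of the following changes it still does, but the integrand on the left is at least $c/x_n$ for $2s<x_n<1$, so the left side diverges.
\begin{enumerate}
\item Replace $\mathcal{T}_\delta$ by $\mathcal{R}_\delta$. Here one takes $y=x-\delta(x)e_n$.
\item Replace $m$ by the non-monotone map $\varphi(y_n/s)e_1$. One takes the same $y$.
\item Replace $\delta$ by $\ell|x_n|+2s$ with $\ell>1$. One takes $y_n=-s$, at horizontal distance $\sqrt{\ell^2-1}\,x_n$ from $x$.
\end{enumerate}

\subsection{The cost of a velocity field}

\begin{definition}
\label{costdef}
For a vector field $u$ on $\T^n$, define
$$
\|u\|_*=\inf\ \sum_{i=1}^k\|A_i\|\,|Dm_i|([0,1)^n).
$$
The infimum is over all finite representations $u=\sum_{i=1}^kA_im_i$ almost everywhere on $\R^n$, in which each $A_i$ is a constant skew-symmetric matrix and each $m_i$ is a monotone map whose derivative is a periodic measure.
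A time-dependent field has \emph{cost at most $\cost$} if $\|u_t\|_*\le g(t)$ for almost every $t$, where $\int_0^Tg\,dt\le\cost$.
\end{definition}

The representation may change arbitrarily from one time to the next.
One always has $|Du|(\T^n)\le\|u\|_*$, and mollification does not increase $\|u\|_*$.

\begin{corollary}
\label{radcor}
Let $u$ be a continuous vector field on $\T^n$, and let $\delta:\T^n\to[0,\sqrt n]$ be $1$-Lipschitz.
Then
$$
\int_{\T^n}\mathcal{R}_\delta u\,dx\le C\|u\|_*.
$$
\end{corollary}
\begin{proof}
Suppose first that $u=\sum A_im_i$ with smooth $m_i$.
By (\ref{skew}), $\mathcal{R}_\delta u\le\sum\|A_i\|\,\mathcal{T}_\delta m_i$.
Apply Theorem \ref{maxthm} with $E=[0,1)^n$, noting that $E^*$ is covered by $C$ unit cells.
For a general representation, mollify each $m_i$.
The resulting fields converge uniformly to $u$, so their radial maximal functions converge pointwise, and Fatou's lemma applies.
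\end{proof}

\section{Mixing bounds}
\label{sect:mix}

\subsection{Smooth velocity fields}
We begin with smooth fields, and allow compression as in Bressan's original formulation.

\begin{theorem}
\label{distthm}
Let $u\in L^1([0,T];C^1(\T^n))$ have cost at most $\cost$, and let its flow $X$ have compression constant $L$.
For a nonempty closed set $K\subset\T^n$, put $d_t(x)=\dist(X_t(x),X_t(K))$.
Then
$$
\int_{\T^n\setminus K}\int_0^T|\partial_t\log d_t(x)|\,dt\,dx\le CL\cost.
$$
\end{theorem}
\begin{proof}
See Appendix \ref{app:dist}.
\end{proof}

\begin{corollary}[Exponential mixing bound]
\label{mixcor}
Under the same hypotheses, the image under $X_T$ of any open ball of radius $r\le1/2$ contains an open ball of radius
$$
\frac r2\exp\left(-CL\cost/r^n\right).
$$
In particular, if $X_T$ mixes to scale $\epsilon\le1/16$, then $\log(1/\epsilon)\le CL\cost$.
\end{corollary}
\begin{proof}
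Let $K$ be the complement of the ball.
On the concentric ball of radius $r/2$ one has $d_0\ge r/2$.
By Theorem \ref{distthm}, some $x$ in this smaller ball satisfies $\log(d_0(x)/d_T(x))\le CL\cost/r^n$.
The ball $B(X_T(x),d_T(x))$ misses $X_T(K)$, which proves the first claim.
For the second, take a ball of radius $1/4$ inside one half of the torus.
\end{proof}

The exponential rate cannot be improved.
Alternating sine shears with random phases mix exponentially fast \cite{BCZG}, and by Section \ref{sect:shear} their cost grows linearly in time.

\subsection{Stability}
The next estimate has the same logarithmic form as the one proved in \cite{CDL} for gradients in $L^p$, $p>1$.
No regularity is required of the second field.

\begin{theorem}
\label{stabthm}
Let $u$ be bounded and divergence-free with cost at most $\cost$, and let $X$ be its regular Lagrangian flow.
Let $Y$ be a regular Lagrangian flow, with compression constant $L$, of an integrable field $v$.
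Then for $0<\eta<R\le1$,
\begin{equation}
\label{stab}
\left|\{x:\dist(X_T(x),Y_T(x))>R\}\right|\le\frac{CL}{\log(R/\eta)}\left(1+\cost+\frac{\|u-v\|_{L^1([0,T]\times\T^n)}}{\eta}\right).
\end{equation}
\end{theorem}
\begin{proof}
See Appendix \ref{app:stab}.
\end{proof}

\subsection{Nonsmooth velocity fields}
Our second main result allows the gradient to be singular.

\begin{theorem}
\label{roughthm}
Let $u$ be bounded and divergence-free with cost at most $\cost$, and let $X$ be its regular Lagrangian flow.
\begin{enumerate}
\item For every open ball $B$ of radius $r\le1/2$ there is an open ball $B'$ of radius $(r/2)\exp(-C\cost/r^n)$ such that $X_T^{-1}(B')\subset B$ up to a null set.
In particular, mixing to scale $\epsilon\le1/16$ requires $\log(1/\epsilon)\le C\cost$.
\item Let $0<r<R\le1$.
For every $x$ outside a set of measure at most $C(1+\cost)/\log(R/r)$, one has $\dist(X_T(x),X_T(y))\le R$ for almost every $y\in B(x,r)$.
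\end{enumerate}
\end{theorem}
\begin{proof}
See Appendix \ref{app:stab}.
\end{proof}

\begin{remark}
Both conclusions concern almost every point of a ball.
Estimates based on the Hardy--Littlewood maximal function, such as those of \cite{CDL}, discard a set of small positive measure from the ball.
\end{remark}

\section{The zero-diffusion limit}
\label{sect:diff}

Let $u$ be as in Theorem \ref{stabthm}, let $W$ be a standard Brownian motion in $\R^n$, and let $\kappa>0$.
We use the familiar device of passing to the frame that moves with the noise.
For each path, let $Y$ be the regular Lagrangian flow of $v_t(x)=u_t(x+\sqrt{2\kappa}\,W_t)$.
Then $Z_t=Y_t+\sqrt{2\kappa}\,W_t$ solves $dZ_t=u_t(Z_t)\,dt+\sqrt{2\kappa}\,dW_t$.

\begin{corollary}
For $\sqrt{\kappa T}<R\le1$,
$$
\mathbb{E}\left|\{x:\dist(Z_T(x),X_T(x))>2R\}\right|\le\frac{C(1+\cost)}{\log(R/\sqrt{\kappa T})}.
$$
\end{corollary}
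\begin{proof}
Put $\eta=\sqrt{\kappa T}$.
Since $\|u_t-v_t\|_{L^1}\le\sqrt{2\kappa}\,|W_t|\,\|u_t\|_*$, we have $\mathbb{E}\|u-v\|_{L^1}\le C\eta\cost$.
Now take expectations in (\ref{stab}) with $L=1$.
The remaining event $\sqrt{2\kappa}\,|W_T|>R$ has probability at most $C\eta/R\le C/\log(R/\eta)$.
\end{proof}

Thus, at bounded cost per unit time, noise needs a time of order at least $\log(1/\kappa)$ to move typical particles a fixed distance from their deterministic positions.

\section{Examples}
\label{sect:ex}

\subsection{Shears in every dimension}
\label{sect:shear}
Let $u(x)=U(\langle k,x\rangle)\,a$, where $k\in\Z^n\setminus\{0\}$, $a$ is a unit vector orthogonal to $k$, and $U$ is periodic and of bounded variation.
Let $U=U_+-U_-$ be the Jordan decomposition into nondecreasing functions, and put
$$
\hat k=k/|k|,\qquad m_\pm(x)=U_\pm(\langle k,x\rangle)\,\hat k,\qquad A=a\hat k^\top-\hat ka^\top.
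$$
The maps $m_\pm$ are monotone, $\|A\|=1$, and $u=Am_+-Am_-$.
Hence $\|u\|_*=|Du|(\T^n)$.

By Theorem \ref{roughthm}, Bressan's inequality (\ref{conj}) holds in every dimension for bounded fields that have this form at each time, with $k$, $a$ and $U$ all depending on time.
For $n=2$ this is Theorem 1 of \cite{cooperman}.
For $n\ge3$ the argument does not cover general unidirectional fields whose profile depends on several variables.

\subsection{Semiconvex Hamiltonians}
\label{sect:semi}
Let $u=J\nabla\psi$ be as in (\ref{ham}), with $\psi$ periodic and $D^2\psi\ge-\lambda I$ in the sense of distributions.
The maps $m_1(x)=\nabla\psi(x)+\lambda x$ and $m_2(x)=\lambda x$ are monotone, and $u=Jm_1-Jm_2$.
Each $Dm_i$ is a positive semidefinite matrix of measures whose trace has mass $n\lambda$ per unit cell.
Therefore
$$
\|u\|_*\le2n\lambda,
$$
and (\ref{mainintro}) follows from Theorem \ref{roughthm}.
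(A periodic function with $D^2\psi\ge-\lambda I$ has $|\nabla\psi|\le C\lambda$, so a change of time makes $u$ bounded.)
Since $\|\cdot\|_*$ is a seminorm, the corresponding bound holds for differences of semiconvex Hamiltonians, and for sums of such fields and shears.

\subsection{The semigeostrophic equations}
In dual variables, the periodic semigeostrophic equations for a probability density $\alpha_t$ on $\T^n$, $n=2,3$, read \cite{BB,loeper}
$$
\partial_t\alpha+\nabla\cdot(\alpha u)=0,\qquad u_t(x)=J(x-\nabla P^*_t(x)).
$$
Here $J$ rotates the first two coordinates through a right angle and annihilates the third.
The function $P_t^*$ is convex, $P_t^*-|x|^2/2$ is periodic, and $\nabla P_t^*$ pushes $\alpha_t$ forward to Lebesgue measure.

If $\alpha_0$ is bounded above and away from zero, then $P^*_t\in W^{2,p}_{\rm loc}$ for some $p>1$ depending on these bounds \cite{DFS}, and \cite{CDL} applies with a rate that also depends on them.
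That route is not available when the density vanishes on an open set, as it does for a patch.
On the other hand, Section \ref{sect:semi} gives $\|u_t\|_*\le2n$ for every solution.
Theorems \ref{ambthm} and \ref{roughthm} then give the following.

\begin{corollary}
Let $\alpha$ be any bounded weak solution.
If $\alpha_0$ equals a constant on a ball of radius $r\le1/2$, then $\alpha_t$ equals the same constant almost everywhere on a ball of radius $(r/2)\exp(-Ct/r^n)$, where $C$ is an absolute constant.
\end{corollary}

\section{Conclusion}
The total variation of a velocity field does not give an exponential bound on mixing.
We have shown that the total variation of its monotone constituents does, when these enter through skew-symmetric matrices.
This settles the question for semiconvex Hamiltonians and for plane-wave shears in all dimensions, and gives logarithmic stability for the same flows.
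All of these statements follow from the static inequality (\ref{maxineq}).

It would be interesting to allow arbitrary matrices $A_i$ in Definition \ref{costdef}, assuming only that the resulting flow is nearly incompressible.
We also do not know whether the estimate in part 2 of Theorem \ref{roughthm} holds at all scales simultaneously, with one exceptional set for each ratio $R/r$.

\appendix
\section{Proof of Theorem \ref{maxthm}}
\label{app:max}

Fix the exponents
$$
\beta=\frac{n}{2n+1}<\frac12,\qquad\gamma=(1-\beta)(n-1)-\beta>0,
$$
and note that
\begin{equation}
\label{gain}
\gamma-\beta(n-1)=-\frac1{2n+1}.
\end{equation}
For a $C^1$ monotone map $m$, let $S(y)\ge0$ be the symmetric part of $Dm(y)$.
Let $e(y)$ be a Borel choice of unit eigenvector for the largest eigenvalue of $S(y)$.

In the next two lemmas, $m$ is $C^1$ and monotone with $m(0)=0$, and
$$
\Theta=\max_{|y|\le1}\ (1-|y|)^\beta|m(y)|.
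$$
The first lemma shows that the transverse part of $m$ is bounded by $C\Theta$ right up to the boundary.

\begin{lemma}
\label{circlelemma}
There is a constant $C_0=C_0(n)$ such that $|m(y)\wedge y|\le C_0\Theta$ for all $|y|\le1$.
\end{lemma}
\begin{proof}
Let $y^\perp$ be any vector orthogonal to $y$ with $|y^\perp|=|y|$.
Join $y$ to $0$ by the semicircle
$$
\xi(s)=\tfrac12\left(y+y\cos2s+y^\perp\sin2s\right),\qquad0\le s\le\pi/2.
$$
Then $\xi'(0)=y^\perp$, $|\xi''|\le2$ and $|\xi(s)|=|y|\cos s$.
By monotonicity,
$$
\frac{d}{ds}\langle m(\xi),\xi'\rangle=\langle Dm(\xi)\xi',\xi'\rangle+\langle m(\xi),\xi''\rangle\ge-2|m(\xi)|\ge-2\Theta(1-\cos s)^{-\beta}.
$$
Integrating, and using $m(\xi(\pi/2))=m(0)=0$, we obtain
$$
\langle m(y),y^\perp\rangle\le2\Theta\int_0^{\pi/2}(1-\cos s)^{-\beta}\,ds.
$$
The integral is finite because $2\beta<1$.
The maximum of the left side over $y^\perp$ is $|m(y)\wedge y|$.
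\end{proof}

The second lemma bounds $\Theta$ by the part of $Dm$ that is aligned with the radial direction.

\begin{lemma}
\label{alignlemma}
There is a constant $\Lambda=\Lambda(n)$ such that, for some integer $j\ge1$,
$$
\Theta\le C\,2^{j\gamma}\int_{U_j}|Dm|\,dy,\qquad
U_j=\left\{y:\ |y|\le1-2^{-j},\ \ |e(y)\wedge y|\le\Lambda2^{-j\beta}|y|\right\}.
$$
\end{lemma}
\begin{proof}
Set
$$
C_1=2C_0+4,\qquad c_1=\frac1{16C_1},\qquad M=2\cdot4^{1/\beta},
$$
and choose $h_0=h_0(n)>0$ with $Mh_0\le1/2$ and $C_1h_0^\beta\le1/4$.
We may assume $\Theta>0$.
Let the maximum defining $\Theta$ be attained at $y_0$, and put $h=1-|y_0|>0$, $p=m(y_0)$ and $P=|p|$.
Then $\Theta=Ph^\beta$ and
\begin{equation}
\label{growth}
|m(y)|\le P\left(\frac{h}{1-|y|}\right)^\beta,\qquad|y|<1.
\end{equation}

(a) \emph{The case $h\ge h_0$.}
We use the standard local bound for monotone maps (cf.\ \cite{AA}).
Let $\bar m$ be the mean of $m$ over $B'=B(0,1-h_0/2)$.
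If $|y|\le1-h_0$ and $|z-y|<h_0/2$, then $z\in B'$, and monotonicity gives
$$
\langle m(y)-\bar m,z-y\rangle\le\langle m(z)-\bar m,z-y\rangle\le|m(z)-\bar m|.
$$
Integrate the positive part of the left side over $z\in B(y,h_0/2)$.
With the Poincar\'e inequality, this yields
$$
|m(y)-\bar m|\le C\int_{B'}|m-\bar m|\le C\int_{B'}|Dm|.
$$
Applying this at $y_0$ and at $0$ gives $\Theta\le P\le C\int_{B'}|Dm|$.
Fix $j_0=j_0(n)$ with $2^{-j_0}\le h_0/2$, and require $\Lambda\ge2^{j_0\beta}$.
Then $B'\subset U_{j_0}$, and the lemma holds with $j=j_0$.

From now on $h<h_0$.

(b) \emph{A flat cylinder around $y_0$.}
Choose orthonormal coordinates $y=(z,t)\in\R^{n-1}\times\R$ in which $y_0=(0,1-h)$, and write $m=(m',m_n)$ and $p=(p',p_n)$.
Put $w=c_1h^{1-\beta}$ and
$$
Q=\{(z,t):\ |z|\le w,\ \ 1-Mh\le t\le1-h/2\}.
$$
Since $\beta<1/2$, we have $w\le h^\beta$ and $w^2\le h/4$.
On $Q$ we have $t\ge1/2$, so $|y|\le t+w^2$ and
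\begin{equation}
\label{depth}
1-|y|\ge(1-t)/2\ge h/4.
\end{equation}
By (\ref{growth}), $|m|\le2P$ on $Q$, and
\begin{equation}
\label{bottom}
|m|\le(2/M)^\beta P=P/4\qquad\mbox{on the face }t=1-Mh.
\end{equation}
By Lemma \ref{circlelemma}, $|tm'-m_nz|\le|m\wedge y|\le C_0Ph^\beta$.
Therefore
\begin{equation}
\label{tangential}
|m'|\le2(C_0Ph^\beta+2Pw)\le C_1Ph^\beta\qquad\mbox{on }Q.
\end{equation}
In particular $|p'|\le P/4$.
Monotonicity between $0$ and $y_0$ gives $p_n\ge0$, and hence $p_n\ge3P/4$.
For $y=(z,1-h/2)\in Q$, monotonicity between $y_0$ and $y$ gives
$$
\frac h2\,(m_n(y)-p_n)\ge-|m'(y)-p'|\,|z|\ge-2C_1Ph^\beta\cdot c_1h^{1-\beta}=-\frac{Ph}8.
$$
Thus
\begin{equation}
\label{top}
m_n\ge P/2\qquad\mbox{on the face }t=1-h/2.
\end{equation}

(c) \emph{Most of the trace of $S$ on $Q$ is in the direction $e_n$.}
Let $\omega$ be the volume of the unit ball in $\R^{n-1}$, and put $I=\omega w^{n-1}P/4$.
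By (\ref{bottom}) and (\ref{top}),
$$
\int_Q\tr S\ge\int_QS_{nn}=\int_Q\partial_tm_n\ge I.
$$
Let $\sigma=\tr S-S_{nn}=\nabla_z\cdot m'$, which is nonnegative.
The divergence theorem on each slice $t={\rm const}$, together with (\ref{tangential}), gives
$$
\int_Q\sigma\le Mh\cdot(n-1)\omega w^{n-2}\cdot C_1Ph^\beta=C_2h^{2\beta}I,\qquad C_2=\frac{4M(n-1)C_1}{c_1}.
$$
Let $G$ be the set of points of $Q$ at which $\tr S>0$ and $\sigma\le2C_2h^{2\beta}\tr S$.
The last estimate shows that $\int_{Q\setminus G}\tr S\le I/2$, so $\int_G\tr S\ge I/2$.
Since $I$ is a dimensional constant times $Ph^{(1-\beta)(n-1)}=\Theta h^\gamma$, we conclude that
\begin{equation}
\label{massbound}
\Theta\le Ch^{-\gamma}\int_G|Dm|.
\end{equation}

(d) \emph{Alignment.}
Let $y\in G$ and write $e(y)=(e',e'')\in\R^{n-1}\times\R$.
Because $S\ge(\tr S/n)\,ee^\top$, we have $\sigma\ge(\tr S/n)|e'|^2$, and so $|e'|^2\le2nC_2h^{2\beta}$.
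Using $|y|\ge1/2$,
$$
|e(y)\wedge y|\le|e'|+|z|\le Ch^\beta|y|.
$$
Choose $j$ with $2^{-j}\le h/4<2^{1-j}$.
By (\ref{depth}) and the last display, $G\subset U_j$ if $\Lambda(n)$ is large enough.
The lemma now follows from (\ref{massbound}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{maxthm}]
For $j\ge1$, let $V_j$ be the set of pairs $(x,y)$ such that
$$
\delta(x)>0,\qquad|y-x|\le(1-2^{-j})\delta(x),\qquad|e(y)\wedge(y-x)|\le\Lambda2^{-j\beta}|y-x|.
$$
When $\delta(x)>0$, apply Lemmas \ref{circlelemma} and \ref{alignlemma} to the monotone map $\zeta\mapsto(m(x+\delta(x)\zeta)-m(x))/\delta(x)$.
Its derivative is $Dm(x+\delta(x)\zeta)$, so we obtain
\begin{equation}
\label{pointwise}
\mathcal{T}_\delta m(x)\le C\sum_{j\ge1}2^{j\gamma}\,\delta(x)^{-n}\int\mathbf{1}_{V_j}(x,y)\,|Dm(y)|\,dy.
\end{equation}

Now fix $y$ and $j$.
If $(x,y)\in V_j$, the $1$-Lipschitz property gives $2^{-j}\delta(x)\le\delta(y)\le2\delta(x)$.
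Hence $\delta(y)>0$, and
$$
|x-y|\le2^j\delta(y),\qquad\delta(x)\ge\max\{|x-y|,\delta(y)/2\}.
$$
Moreover, $x-y$ lies in a double cone with axis $e(y)$ and solid angle at most $C2^{-j\beta(n-1)}$.
In polar coordinates about $y$,
$$
\int\mathbf{1}_{V_j}(x,y)\,\delta(x)^{-n}\,dx
\le C2^{-j\beta(n-1)}\int_0^{2^j\delta(y)}\frac{r^{n-1}\,dr}{\max\{r,\delta(y)/2\}^n}
\le C(1+j)\,2^{-j\beta(n-1)}.
$$
If $x\in E$ and $(x,y)\in V_j$, then $y\in E^*$.
Integrating (\ref{pointwise}) over $E$, and using Tonelli's theorem and (\ref{gain}), we arrive at
$$
\int_E\mathcal{T}_\delta m\,dx\le C\sum_{j\ge1}(1+j)\,2^{-j/(2n+1)}\int_{E^*}|Dm|\,dy.
$$
The series converges.
\end{proof}

\section{Proof of Theorem \ref{distthm}}
\label{app:dist}

We differentiate the distance to the advected set, as in \cite{cooperman}.
Let $u\in L^1([0,T];C^1(\T^n))$ have flow $X$, let $K$ be nonempty and closed, and put
$$
\delta_t=\dist(\cdot,X_t(K)),\qquad F_t=\mathcal{R}_{\delta_t}u_t.
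$$
The function $F$ is jointly measurable, and by Corollary \ref{radcor},
\begin{equation}
\label{Fbound}
\int_0^T\int_{\T^n}F_t\,dx\,dt\le C\cost.
\end{equation}

\begin{lemma}
\label{derivlemma}
Let $y(t)$ be an absolutely continuous curve in $\T^n$.
Then $f(t)=\delta_t(y(t))$ is absolutely continuous, and for almost every $t$ with $f(t)>0$,
$$
|f'(t)|\le f(t)\,F_t(y(t))+|y'(t)-u_t(y(t))|.
$$
\end{lemma}
\begin{proof}
Lift everything to $\R^n$.
For $s<t$ we have $|f(t)-f(s)|\le\int_s^t(|y'|+\|u_\tau\|_\infty)\,d\tau$, so $f$ is absolutely continuous.
Almost every $t\in(0,T)$ is a point of differentiability of $f$ and $y$, and a Lebesgue point of $\tau\mapsto u_\tau\in C(\T^n)$.
At such a time, every trajectory of $X$ is differentiable with velocity given by $u_t$.

Suppose $f(t)>0$, and let $b=X_t(a)$, $a\in K$, be a point of $X_t(K)$ nearest to $y(t)$.
The function $s\mapsto|y(s)-X_s(a)|$ is at least $f(s)$, with equality at $s=t$.
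The two derivatives at $t$ therefore agree:
$$
f'(t)=\frac{\langle u_t(y(t))-u_t(b),\,y(t)-b\rangle}{f(t)}+\frac{\langle y'(t)-u_t(y(t)),\,y(t)-b\rangle}{f(t)}.
$$
Since $|y(t)-b|=f(t)=\delta_t(y(t))$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{distthm}]
For $x\notin K$, the continuous function $t\mapsto d_t(x)$ is positive, because $X_t$ is a homeomorphism.
Lemma \ref{derivlemma} with $y(t)=X_t(x)$ gives $|\partial_t\log d_t(x)|\le F_t(X_t(x))$ for almost every $t$.
Integrate in $t$ and $x$, and use the compression bound and (\ref{Fbound}).
\end{proof}

\section{Proofs of Theorems \ref{stabthm} and \ref{roughthm}}
\label{app:stab}

\subsection{The smooth case}
Suppose first that $u\in L^1([0,T];C^1(\T^n))$ is divergence-free.
Given $R\le1$, put $q=\lceil\sqrt n/R\rceil$, and let $\Gamma$ be the set of points of $\T^n$ having some coordinate in $q^{-1}\Z$.
The components of $\T^n\setminus\Gamma$ are cubes of diameter at most $R$.
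Since $|\{\dist(\cdot,\Gamma)\le sR\}|\le Cs$ for all $s>0$, we have $\int\log^+(R/\dist(z,\Gamma))\,dz\le C$.

Apply Theorem \ref{distthm} to the null set $K=X_T^{-1}(\Gamma)$.
As $X_T$ preserves volume, we obtain
\begin{equation}
\label{initial}
\int_{\T^n}\log^+\frac R{d_0(x)}\,dx\le C(1+\cost),\qquad d_0=\dist(\cdot,K).
\end{equation}
The connected set $X_T(B(x,d_0(x)))$ misses $\Gamma$, and hence
\begin{equation}
\label{samecell}
\dist(X_T(x),X_T(y))\le R\qquad\mbox{whenever }\dist(x,y)<d_0(x).
\end{equation}

Now let $Y$ be as in Theorem \ref{stabthm}.
Consider $x\notin K$ such that $t\mapsto Y_t(x)$ is an integral curve of $v$ and $\dist(X_T(x),Y_T(x))>R$.
The continuous path $t\mapsto X_T(X_t^{-1}(Y_t(x)))$ joins $X_T(x)$ to $Y_T(x)$, so it meets $\Gamma$.
Thus $f(t)=\delta_t(Y_t(x))$, which starts at $d_0(x)$, vanishes at some first time $\tau\le T$.
Following \cite{CDL}, we regularise the logarithm at scale $\eta$.
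Integrating the derivative of $\log(f+\eta)$ over $[0,\tau]$ and using Lemma \ref{derivlemma},
$$
\log\left(1+\frac{d_0(x)}\eta\right)\le\int_0^T\left(F_t+\frac{|u_t-v_t|}\eta\right)(Y_t(x))\,dt.
$$
On the other hand,
$$
\log\frac R\eta\le\log^+\frac R{d_0(x)}+\log\left(1+\frac{d_0(x)}\eta\right).
$$
We integrate over all such $x$.
The compression bound for $Y$, together with (\ref{Fbound}) and (\ref{initial}), gives (\ref{stab}).

\subsection{Passage to the limit}
Let $u$ be bounded and divergence-free with cost at most $\cost$.
Its spatial mollifications $u^k$ are divergence-free, have cost at most $\cost$, and converge to $u$ in $L^1$.
Denote their flows by $X^k$.
Apply the smooth case of (\ref{stab}) to $u^k$, with $v=u$ and $Y=X$.
Letting $k\to\infty$ and then $\eta\to0$ shows that $X^k_T\to X_T$ in measure.
After passing to a subsequence, $X_T^k\to X_T$ almost everywhere.

\begin{proof}[Proof of Theorem \ref{stabthm}]
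Almost every $x$ with $\dist(X_T(x),Y_T(x))>R$ satisfies $\dist(X^k_T(x),Y_T(x))>R$ for all large $k$.
Apply the smooth case to $u^k$ and $v$, and use Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{roughthm}]
For part 1, let $\rho=(r/2)\exp(-C\cost/r^n)$.
Corollary \ref{mixcor} provides points $z_k$ with $\dist(X_T^k(a),z_k)\ge\rho$ for all $a\notin B$.
If $z$ is a limit point of the $z_k$, then $\dist(X_T(a),z)\ge\rho$ for almost every $a\notin B$.
Take $B'=B(z,\rho)$.
The statement about mixing follows as in Corollary \ref{mixcor}.

For part 2, let $d_0^k$ be the function in (\ref{initial}) for the flow $X^k$.
By Chebyshev's inequality, $|\{d_0^k<r\}|\le C(1+\cost)/\log(R/r)$.
By Fatou's lemma, the same bound holds for the set of $x$ with $d_0^k(x)<r$ for all large $k$.
For every other $x$, (\ref{samecell}) gives infinitely many $k$ such that $\dist(X^k_T(x),X^k_T(y))\le R$ for all $y\in B(x,r)$.
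Convergence almost everywhere completes the proof.
\end{proof}

\end{document}
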